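\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\tG}{\widetilde\Gamma}

\begin{document}

\title{Fixed Point Free Symplectomorphisms Smoothly Isotopic to the Identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A symplectomorphism of a closed simply connected manifold has a fixed point as soon as it is isotopic to the identity through symplectomorphisms. This is the weakest form of the Arnold conjecture. We prove that an isotopy through diffeomorphisms is not enough. In every even dimension at least ten, we construct a closed simply connected symplectic manifold with a symplectomorphism which is smoothly isotopic to the identity and has no fixed point. The same construction gives a simply connected projective manifold with a fixed point free automorphism homotopic to the identity.
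\end{abstract}

\section{Introduction}

The Poincar\'e--Birkhoff theorem and its generalization conjectured by Arnold \cite{Arn} are at the origin of symplectic topology. They express that a symplectic map has fixed points which topology alone does not predict. After the works of Conley and Zehnder \cite{CZ}, Floer \cite{Fl}, Fukaya and Ono \cite{FO}, and Liu and Tian \cite{LT}, it is known that a non-degenerate Hamiltonian diffeomorphism of a closed symplectic manifold has at least as many fixed points as the sum of the rational Betti numbers. In particular, every Hamiltonian diffeomorphism has a fixed point, even when the Euler characteristic vanishes.

One would like to know how far this phenomenon extends outside the Hamiltonian group. For a symplectic isotopy, the answer depends on the flux \cite{LO}, as the translations of a torus show. On a simply connected manifold there is no flux. There, every symplectomorphism $C^1$-close to the identity has fixed points \cite{We}, and so has every symplectomorphism which is symplectically isotopic to the identity. However, Seidel discovered that a symplectomorphism can be isotopic to the identity smoothly without being so symplectically, see \cite{Se}. This leaves the following question: \emph{on a closed simply connected symplectic manifold, does every symplectomorphism which is smoothly isotopic to the identity have a fixed point?}

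By the Lefschetz formula, the answer is positive if the Euler characteristic is not zero, and hence in dimensions two and four. Accordingly, the familiar fixed point free maps, such as Enriques involutions or the free automorphisms of K3 surfaces in \cite{Og}, act non-trivially on homology. For the standard smoothly trivial symplectomorphisms, the even powers of Dehn twists in dimension four, Floer cohomology can force additional fixed points \cite{JYZ}. Several strong forms of the Arnold conjecture have been disproved: see \cite{BHS} for Hamiltonian homeomorphisms, and \cite{Ji,OAI,BK} for degenerate Hamiltonian diffeomorphisms. All these examples have at least one fixed point. To our knowledge, the question above was unanswered in higher dimensions, even with homotopy in the place of isotopy.

Here we answer it in the negative. Our map has finite order, and it is a product of four commuting maps of prime order. Each factor has fixed points, but no point is fixed by all of them. To see that one factor is topologically trivial, we divide the manifold by another factor. Homology does not detect this collapse, except at one prime, and on the quotient the first factor is essentially a rotation. Localization and surgery theory then produce a smooth isotopy on the original manifold.

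Some ingredients are classical. The use of composite orders to get rid of fixed points goes back to Conner and Floyd \cite{CF}. Our manifolds carry local circle actions in the spirit of Cheeger and Gromov \cite{CG}, arranged as in Schoen's fibre products of elliptic surfaces \cite{Sc}. Fibrewise translations are a known source of homologically trivial automorphisms, see \cite{CL}. Finally, Proposition~\ref{p.surgery} is a version at one prime of Sullivan's description of isotopy classes up to finite ambiguity \cite{Su}.

\subsection{Definition of the family of symplectomorphisms}\label{s.model}

We write $\mu_k$ for the group of $k$-th roots of unity. For two distinct primes $p$ and $q$, consider the complex curve
$$
C(p,q)=\Big\{(x,y)\in\PP^1\times\PP^1;\ y^q=\frac{x^p-1}{x^p+1}\Big\}.
$$
The two sides of the equation have disjoint sets of critical values, so the curve is smooth. It is connected, since its bidegree is positive. The cyclic group $\mu_p\times\mu_q$ acts on it coordinatewise. We use two properties of this action, which are symmetric in $p$ and $q$.
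\begin{itemize}
\item[(C1)] Exactly four orbits have a non-trivial stabilizer: $\{x=0\}$ and $\{x=\infty\}$, with stabilizer $\mu_p$, and $\{y=0\}$ and $\{y=\infty\}$, with stabilizer $\mu_q$. In particular, a generator of $\mu_p\times\mu_q$ has no fixed point.
\item[(C2)] The coordinate $x$ identifies the quotient by $\mu_q$ with $\PP^1$, and $y$ identifies the quotient by $\mu_p$ with $\PP^1$. The quotient by the whole group is a sphere.
\end{itemize}

Fix four distinct odd primes $p_1,q_1,p_2,q_2$. For $i=1,2$, put $n_i=p_iq_i$, $C_i=C(p_i,q_i)$ and $G_i=\mu_{p_i}\times\mu_{q_i}$. Choose a generator $g_i$ of $G_i$ and a $G_i$-invariant K\"ahler form on $C_i$. The group $G=G_1\times G_2$ acts on $C=C_1\times C_2$. It is cyclic of order $N=n_1n_2$, with generator $g=g_1g_2$.

\begin{definition}
A \emph{lattice datum} consists of a symplectic vector space $V$, a lattice $\Lambda\subset V$, a surjective homomorphism $\chi\colon\Lambda\to G$, and linear symplectic involutions $A_1,\dots,A_m$ preserving $\Lambda$, with the following property. If $V_j^\pm=\ker(A_j\mp1)$ and $\Lambda_j=\Lambda\cap V_j^-$, then $\dim V_j^-=2$ and
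\begin{equation}\label{e.kernel}
\ker\chi=\Lambda_1+\dots+\Lambda_m .
\end{equation}
\end{definition}

We have two examples in mind.
\begin{enumerate}
\item Let $V=\R^4$, with basis $(\eps_k)$ and form $dt_1\wedge dt_2+dt_3\wedge dt_4$. Let $\Lambda=\Z^4$ and $\chi(t)=g^{t_4}$. Put
$$
\Lambda_1=\langle \eps_1,\ \eps_2\rangle,\qquad
\Lambda_2=\langle \eps_1+\eps_3,\ (1-N)\eps_2+N\eps_4\rangle .
$$
The symplectic form takes the value $1$ on each of these two pairs, so that $\Lambda=\Lambda_j\oplus\Lambda_j^\perp$. Let $A_j$ be $-1$ on $\Lambda_j$ and $+1$ on $\Lambda_j^\perp$. Since $\Lambda_1+\Lambda_2=\langle\eps_1,\eps_2,\eps_3,N\eps_4\rangle$, condition \eqref{e.kernel} holds.
\item Let $V=\{t\in\C^N;\ \sum t_k=0\}$, with the standard K\"ahler form. Let $R=V\cap\Z^N$, and let $P$ be the orthogonal projection of $\Z^N$ to $V$, so that $P/R\cong\Z/N$. Put $\Lambda=P+iR$, and let $A_j$, $1\le j<N$, exchange the coordinates $j$ and $j+1$. Then $\Lambda_j=\Z[i](\eps_j-\eps_{j+1})$, and these lattices span $R+iR$. We take for $\chi$ the projection to $\Lambda/(R+iR)\cong G$.
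\end{enumerate}

Fix a lattice datum. Since $\lambda-A_j\lambda\in\Lambda_j$ for $\lambda\in\Lambda$, we have $\chi\circ A_j=\chi$. Choose $e\in\Lambda$ with $\chi(e)=g$. By \eqref{e.kernel}, we can write
$$
e=b_1+\dots+b_m,\qquad b_j\in\tfrac1N\Lambda_j .
$$
Let $\HH$ be the hyperbolic plane, and let $S=\HH/\Gamma$ be a sphere with $2m$ cone points of order $2$ and two cone points of orders $n_1$ and $n_2$. The Fuchsian group $\Gamma$ has standard generators $\gamma_j,\gamma_j',\delta_i$, with defining relations
$$
\gamma_j^2=\gamma_j'^2=\delta_i^{n_i}=\gamma_1\gamma_1'\cdots\gamma_m\gamma_m'\delta_1\delta_2=1 .
$$
We give $W=C\times V\times\HH$ the product symplectic form. Let $\tG$ be the group generated by the symplectomorphisms
\begin{align*}
\tau_\lambda(c,t,z)&=(\chi(\lambda)c,\ t+\lambda,\ z),&
\sigma_i(c,t,z)&=(g_ic,\ t,\ \delta_iz),\\
\rho_j(c,t,z)&=(c,\ A_jt+b_j,\ \gamma_jz),&
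\rho_j'(c,t,z)&=(c,\ A_jt,\ \gamma_j'z),
\end{align*}
where $\lambda\in\Lambda$. The maps $\tau_\lambda$ form a normal subgroup, which we identify with $\Lambda$. We have $\rho_j^2=\rho_j'^2=\sigma_i^{n_i}=1$ and
\begin{equation}\label{e.relation}
\rho_1\rho_1'\cdots\rho_m\rho_m'\sigma_1\sigma_2=\tau_e .
\end{equation}
Hence $\tG/\Lambda=\Gamma$, and $M_0=W/\tG$ is a compact symplectic orbifold which projects to $S$. The action of $G$ on the factor $C$ commutes with $\tG$, and it descends to an effective action on $M_0$.

The singularities of $M_0$ lie over the cone points. To describe them, let $D\subset\HH$ be a small closed disc centred at the fixed point of one of the generators, with a complex coordinate $w$ in which the hyperbolic rotations about the centre are linear.
\begin{itemize}
\item Over $D/\langle\delta_i\rangle$, the orbifold $M_0$ is
\begin{equation}\label{e.Y}
(Y_i^0\times C_{3-i}\times V)/\Lambda,\qquad Y_i^0=(C_i\times D)/\langle\sigma_i\rangle .
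\end{equation}
By (C1), the complex surface $Y_i^0$ has four cyclic quotient singularities, two with group $\mu_{p_i}$ and two with group $\mu_{q_i}$. It carries the circle action $\theta_s[c,w]=[c,e^{2\pi is}w]$. Since $[g_ic,w]=[c,\delta_i^{-1}w]$, the groups $G_i$ and $\Lambda$ act on $Y_i^0$ through this circle action.
\item Over $D/\langle\gamma_j'\rangle$, and over $D/\langle\gamma_j\rangle$ after moving the origin of $V$ to $b_j/2$, the orbifold $M_0$ is
\begin{equation}\label{e.Z}
(Z_j^0\times C\times V_j^+)/(\Lambda/\Lambda_j),\qquad Z_j^0=\big((V_j^-/\Lambda_j)\times D\big)/\pm1 .
\end{equation}
We give $V_j^-$ a compatible complex structure, the natural one in the second example. Then $Z_j^0$ has four nodes, and $\Lambda/\Lambda_j$ acts on it through the $2$-torsion translations of $V_j^-/\Lambda_j$.
\end{itemize}

Let $Y_i$ and $Z_j$ be the minimal resolutions of these surfaces. Each singular point is replaced by a chain of rational curves \cite[III.5]{BHPV}, and holomorphic automorphisms lift. The resolutions have K\"ahler forms which coincide with the original ones outside small neighbourhoods of the chains. Indeed, composing a local potential with a convex function, one makes the original form vanish near the singular point, and one then adds a small compactly supported curvature form of a relatively ample line bundle. By averaging, we make these forms invariant under $\theta$ and under the $2$-torsion translations, respectively.

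We replace $Y_i^0$ by $Y_i$ in \eqref{e.Y} and $Z_j^0$ by $Z_j$ in \eqref{e.Z}. In both formulas the group acts freely on the last factor. So we get a closed symplectic manifold $(M,\omega)$ of dimension $\dim V+6$, with a symplectic action of $G$ and an equivariant map $r\colon M\to M_0$. From now on, $f$ is the symplectomorphism of $M$ given by $g$. It has order $N$.

\section{Statement of the main results}

We begin with the properties which hold for all choices of the primes and of the lattice datum.

\begin{theorem}\label{t.A}
Let $(M,\omega,f)$ be as in Section~\ref{s.model}. Then:
\begin{enumerate}
\item If $k$ is prime to $N$, the map $f^k$ has no fixed point.
\item The manifold $M$ is simply connected.
\item The map $f$ is homotopic to the identity.
\end{enumerate}
\end{theorem}

For the first lattice datum, $M$ has dimension ten whatever the primes are. Taking them large, we can improve the homotopy to a smooth isotopy. This gives our main result.

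\begin{theorem}\label{t.B}
For every $d\ge5$ there are a closed simply connected symplectic manifold of dimension $2d$ and a symplectomorphism of it, of finite order, which is smoothly isotopic to the identity and has no fixed point. Given $k_0\geq1$, they can be chosen so that there is no periodic point of period at most $k_0$.
\end{theorem}

One may ask whether complex algebraic geometry is more rigid in this respect. At the level of homotopy, the second lattice datum shows that it is not.

\begin{theorem}\label{t.C}
There is a simply connected smooth complex projective variety with an automorphism of finite order which is homotopic to the identity and has no fixed point.
\end{theorem}

\begin{remark}
By \cite{FO,LT}, the maps of Theorem~\ref{t.B} are not symplectically isotopic to the identity. So they define non-trivial torsion elements in the kernel of $\pi_0\mathrm{Symp}\to\pi_0\mathrm{Diff}$. Also, the diagonal of $(M\times M,\omega\oplus-\omega)$ is a simply connected Lagrangian submanifold which is displaced by the smoothly trivial symplectomorphism $\id\times f$.
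\end{remark}

\begin{remark}
We do not know whether Theorem~\ref{t.B} holds in dimensions six and eight, nor whether all periodic points can be removed. In Theorem~\ref{t.C} we do not claim a smooth isotopy: there the dimension grows with the primes, and our surgery argument does not apply.
\end{remark}

\section{The homotopy class of $f$}

This section is devoted to Theorem~\ref{t.A}. The first two items are read from the group $\tG$. For the third one, we show that the quotient of $M$ by one of the groups $\mu_{p_i},\mu_{q_i}$ has the homology of $M$ away from the corresponding prime, and that the other group acts on this quotient by maps isotopic to the identity.

\subsection{Fixed points, fundamental group and homology}

\begin{lemma}\label{l.free}
If $k$ is prime to $N$, then $f^k$ has no fixed point.
\end{lemma}

\begin{proof}
Since $r$ is equivariant, it is enough to work in $M_0$. A fixed point gives $(c,t,z)\in W$ and $\gamma\in\tG$ such that $\gamma(c,t,z)=(g^kc,t,z)$. Moving the point by an element of $\tG$, we may assume that the stabilizer of $z$ in $\Gamma$ is trivial or generated by one of the standard generators. Then $\gamma$ has one of the forms $\tau_\lambda\sigma_i^a$, $\tau_\lambda\rho_j$ or $\tau_\lambda\rho_j'$.

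In the first case, the coordinate $t$ gives $\lambda=0$. So $\gamma$ acts trivially on the curve $C_{3-i}$, and the generator $g_{3-i}^k$ of $G_{3-i}$ fixes a point of this curve. This contradicts (C1). In the other cases, $\lambda$ is $t-A_jt-b_j$ or $t-A_jt$. Hence $\lambda\in\Lambda_j$ and $\chi(\lambda)=1$. Then $g^kc=c$, which contradicts (C1) again.
\end{proof}

We shall use the following elementary fact, see \cite{Arm}.
\begin{itemize}
\item[(A)] If a group acts properly discontinuously on a connected manifold $X$ and is generated by elements having a fixed point, then $\pi_1(X)$ maps onto the fundamental group of the quotient space.
\end{itemize}

\begin{lemma}\label{l.pi1}
The manifold $M$ is simply connected. So is $M/\mu_\ell$, for each $\ell\in\{p_1,q_1,p_2,q_2\}$.
\end{lemma}

\begin{proof}
The elements $\rho_j$, the elements $\tau_\lambda\rho_j'$ with $\lambda\in\Lambda_j$, and the elements $\sigma_i^{p_i}$, $\sigma_i^{q_i}$ have fixed points in $W$. The subgroup which they generate contains $\rho_j$, $\rho_j'$, $\sigma_i$ and $\Lambda_j$. By \eqref{e.relation} it contains $\tau_e$, and by \eqref{e.kernel} it contains $\Lambda$. Thus it is $\tG$, and $\pi_1(W)=\pi_1(C_1)\times\pi_1(C_2)$ maps onto $\pi_1(M_0)$.

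The factor $\pi_1(C_i)$ is carried by a copy of $C_i$ in $W$ lying over the fixed point of $\delta_i$. The projection of this copy to $M_0$ factors through the sphere $C_i/G_i$. Therefore $M_0$ is simply connected. The fibres of $r$ are points or chains of spheres, so $r$ induces an isomorphism of fundamental groups \cite{Sm}. Finally, $\mu_\ell$ has fixed points in $M$ by (C1), and (A) gives the last assertion.
\end{proof}

\begin{lemma}\label{l.homology}
For each $\ell\in\{p_1,q_1,p_2,q_2\}$, the projection $M\to M/\mu_\ell$ induces an isomorphism in homology with coefficients in $\Z[1/\ell]$.
\end{lemma}

\begin{proof}
Cut $S$ along disjoint simple closed curves representing the products $\gamma_j\gamma_j'$. We get discs $S_1,\dots,S_m$, where $S_j$ has orbifold group $\langle\gamma_j,\gamma_j'\rangle$, and a remaining piece $S_0$, whose orbifold group is generated by the products $\gamma_j\gamma_j'$ and by $\delta_1,\delta_2$. Let $M^j$ be the part of $M$ over $S_j$, and let $\tG_j$ be the preimage in $\tG$ of the orbifold group of $S_j$. The group $\tG_0$ acts on $V$ by translations. For $j\ge1$, the group $\tG_j$ acts on $V$ with linear parts in $\{1,A_j\}$.

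Put $e_0=e$, and $e_j=\frac{N+1}{2}(e+A_je)\in\Lambda\cap V_j^+$ for $j\ge1$. In all cases $\chi(e_j)=g$. The flow $(c,t,z)\mapsto(c,t-se_j,z)$ commutes with $\tG_j$. In \eqref{e.Y} and \eqref{e.Z} it only moves the last factor. So it defines a flow on $M^j$, which preserves each boundary component. Its time one map is $f$, because $\tau_{e_j}(c,t-e_j,z)=(gc,t,z)$.

Thus $f$ acts trivially on the homology of $M^0$, of $M^1\sqcup\dots\sqcup M^m$, and of their intersection. By the Mayer--Vietoris sequence, $(f_*-1)^2=0$ on $H_*(M;\Z[1/\ell])$. A generator of $\mu_\ell$ is a power of $f$, so it acts as $1+\nu$ with $\nu^2=0$. From $1=(1+\nu)^\ell=1+\ell\nu$ we get $\nu=0$. By the transfer, $H_*(M/\mu_\ell;\Z[1/\ell])$ is the invariant part of $H_*(M;\Z[1/\ell])$, and the lemma follows.
\end{proof}

\subsection{An isotopy on the quotient}\label{s.quotient}

The four primes play the same role, so we treat $p_1$. In this subsection and in Section~\ref{s.pont} we write $p=p_1$, $q=q_1$, $n=n_1$, $Y^0=Y_1^0$ and $Y=Y_1$. Put
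$$
Q=M/\mu_q,
$$
and let $\pi\colon M\to Q$ be the projection. Let $M_D$ be the part of $M$ over $D/\langle\delta_1\rangle$, and let $Q_D=\pi(M_D)$.

Consider the flow $\alpha_s(x)=e^{2\pi is/p}x$ on $C_1/\mu_q=\PP^1$. The group $\tG$ acts on this sphere by rotations of $x$, so $\alpha$ induces a flow on $M_0/\mu_q$. Outside $M_D$, the resolutions do not involve the factor $C_1$. Hence $\alpha$ is defined on the closure of $Q\setminus Q_D$. We denote by $h$ the generator $e^{4\pi i/p}$ of $\mu_p$, so that $h=\alpha_2$ there.

The flow $\alpha$ does not extend to $Q_D$, because it moves two of the points which were resolved. The next lemma corrects this.

\begin{lemma}\label{l.cap}
There is a path $(\beta_s)_{s\in[0,1]}$ of homeomorphisms of $Y/\mu_q$ with $\beta_0=\id$, $\beta_1=h$, and $\beta_s=\alpha_{2s}$ near the boundary.
\end{lemma}

\begin{proof}
The group generated by $\sigma_1$ and $\mu_q$, acting on $C_1\times D$, contains the rotations of $D$ of order $q$. So, with $u=w^q$,
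$$
Y^0/\mu_q=(\PP^1_x\times D_u)/\mu_p ,
$$
where $\mu_p$ rotates both factors non-trivially. The two singular points of $Y^0$ with group $\mu_q$ project to two points $a,a'$ at which $x\ne0,\infty$. These are smooth points of $Y^0/\mu_q$.

Let $Y'$ be obtained from $Y^0$ by resolving only the two singular points with group $\mu_p$, and put $X=Y'/\mu_q$. This is a normal complex surface with boundary, so it has finitely many singular points. The map $Y/\mu_q\to X$ is a homeomorphism away from the preimages of $a$ and $a'$.

Near a singular point with group $\mu_p$, the surface $Y^0$ is the quotient by $\mu_p$ of a bidisc with coordinates $(x^{\pm1},w)$, and $\mu_q$ acts by rotating $w$. The torus which rotates the two coordinates acts on the minimal resolution $O$ of this neighbourhood, and it commutes with $\mu_q$. Therefore $\alpha$ and $\theta$ define commuting flows on $X$. Choose $\kappa\in\frac1n\Z$ such that $e^{2\pi i/p}\in\mu_p$ acts on $Y$ as $\theta_\kappa$. Then $\alpha_1=\theta_\kappa$ on $X$, and
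$$
\eta_s=\alpha_s\circ\theta_{-\kappa s},\qquad s\in\R/\Z,
$$
is a circle action on $X$.

Let $U$ be the smooth part of the interior of $X$. It is a connected $4$-manifold, invariant under $\eta$. We claim that the orbits of $\eta$ are contractible loops in $U$. They are all freely homotopic, so one orbit is enough. The manifold $O$ is simply connected. It remains so when we remove the finite preimage of the singular set of $X$; call the result $O'$. The group $\mu_q$ has fixed points in $O'$, on the curve $w=0$. By (A), the set $O'/\mu_q$ is simply connected. It is an $\eta$-invariant subset of $U$, and the claim follows.

Let $\iota\colon B^4\sqcup B^4\to U$ be an embedding of two balls centred at $a$ and $a'$. The space of embeddings of $B^4\sqcup B^4$ in $U$ is homotopy equivalent to the space of pairs of frames at two distinct points. The latter fibres over the complement of the diagonal in $U\times U$, with fibre $GL(4,\R)^2$. The diagonal has codimension four, so removing it does not change the fundamental group. By the claim, the loop $s\mapsto\eta_s\circ\iota$ comes from the fundamental group of the fibre, which is $(\Z/2)^2$. Hence the loop $s\mapsto\eta_{2s}\circ\iota$, $s\in[0,1]$, is contractible.

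The restriction map from compactly supported diffeomorphisms of $U$ to embeddings is a fibration \cite{Pa}. So there is a loop $(k_s)$ of diffeomorphisms of $U$, based at the identity and supported in a compact set, such that $k_s\circ\iota=\eta_{2s}\circ\iota$. The homeomorphisms $k_s^{-1}\circ\eta_{2s}$ of $X$ are the identity on the two balls. Therefore they lift to a loop $(k_s')$ of homeomorphisms of $Y/\mu_q$. We set $\beta_s=\theta_{2\kappa s}\circ k_s'$. Then $\beta_1=\theta_{2\kappa}=h$, and $\beta_s=\theta_{2\kappa s}\circ\eta_{2s}=\alpha_{2s}$ near the boundary.
\end{proof}

To use this lemma, we write $M_D$ as a product. Choose a linear form $\xi\colon V\to\R$, with $\xi(\Lambda)\subset\frac1n\Z$, such that each $\lambda\in\Lambda$ acts on $Y$ as $\theta_{\xi(\lambda)}$. Put $F=(C_2\times V)/\Lambda$. Then
\begin{equation}\label{e.product}
M_D=(Y\times C_2\times V)/\Lambda\longrightarrow Y\times F,\qquad
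[y,c_2,t]\longmapsto\big(\theta_{-\xi(t)}y,\ [c_2,t]\big)
\end{equation}
is a diffeomorphism. It is $G_1$-equivariant, with $G_1$ acting on the factor $Y$ only. So it identifies $Q_D$ with $(Y/\mu_q)\times F$. Since $\alpha$ commutes with $\theta$, the flow $\alpha$ becomes $\alpha\times\id$ near the boundary. We have proved the following.

\begin{proposition}\label{p.isotopy}
The maps $H_s$, equal to $\beta_s\times\id$ on $Q_D$ and to $\alpha_{2s}$ elsewhere, form a path of homeomorphisms of $Q$ from the identity to $h$.
\end{proposition}

\subsection{Proof of Theorem \ref{t.A}}

Items \emph{1} and \emph{2} are Lemmas~\ref{l.free} and \ref{l.pi1}. For item \emph{3}, we recall three results on localization from \cite[Chapter II]{HMR}. Here $X$ and $X'$ are finite simply connected complexes, and $X_{(\ell)}$ is the localization of $X$ at a prime $\ell$.
\begin{itemize}
\item[(L1)] A map $X\to X'$ which is an isomorphism in homology with coefficients in $\Z_{(\ell)}$ induces a homotopy equivalence $X_{(\ell)}\to X'_{(\ell)}$.
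\item[(L2)] Two maps $X\to X'$ which become homotopic in $X'_{(\ell)}$, for every prime $\ell$, are homotopic.
\item[(L3)] For a map $u\colon X\to X'$, the group $\pi_1(\Map(X,X'),u)$ is nilpotent, and its localization at $\ell$ is $\pi_1(\Map(X,X'_{(\ell)}),u)$.
\end{itemize}

The quotients of $M$ by $\mu_p$ and $\mu_q$ are finite complexes, and they are simply connected by Lemma~\ref{l.pi1}. Let $\ell\ne q$ be a prime. By Lemma~\ref{l.homology} and (L1), $\pi$ induces an equivalence $M_{(\ell)}\to Q_{(\ell)}$. By Proposition~\ref{p.isotopy}, $\pi\circ h$ is homotopic to $\pi$. So $h$ and the identity become homotopic in $M_{(\ell)}$. For $\ell=q$ we use the projection $M\to M/\mu_p$ instead. It is an equivalence at $q$ and it is invariant under $h$, which gives the same conclusion. By (L2), $h$ is homotopic to the identity on $M$.

The same argument applies to the other three primes. The four subgroups generate $G$, so $f$ is homotopic to the identity. \qed

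\section{Proofs of Theorems \ref{t.B} and \ref{t.C}}

\subsection{Pontryagin classes of the mapping torus}\label{s.pont}

We keep the notation of Section~\ref{s.quotient}. Let
$$
M_h=M\times[0,1]\,/\,(x,1)\sim(hx,0)
$$
be the mapping torus of $h$. The formula $\Pi[x,s]=H_s(\pi(x))$ defines a map $\Pi\colon M_h\to Q$.

\begin{lemma}\label{l.pont}
The Pontryagin classes of $M_h$, with coefficients in $\Z_{(p)}$, belong to the image of $\Pi^*$.
\end{lemma}

\begin{proof}
All cohomology in this proof has coefficients in $\Z_{(p)}$. We exhibit two kinds of classes in the image of $\Pi^*$, and then we show that they generate a ring containing the Pontryagin classes.

The map $M_h\to Q\times S^1$, $[x,s]\mapsto(\Pi[x,s],s)$, is a map of bundles over the circle. By Lemma~\ref{l.homology} it is a cohomology isomorphism on the fibres, hence on the total spaces. As $H^1(Q)=0$, we get
\begin{equation}\label{e.H2}
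H^2(M_h)=\Pi^*H^2(Q).
\end{equation}

Let $B$ be the smooth manifold obtained from the construction of Section~\ref{s.model} when the curve $C_1$ is replaced by a point. Over $D'=D/\langle\delta_1\rangle$, which is a disc with coordinate $w^n$, the manifold $B$ is $D'\times F$. Forgetting $C_1$ gives a smooth $G_1$-invariant map $\varphi\colon M\to B$. Outside $M_D$, it is a fibre bundle with fibre $C_1$ and structure group $G_1$. On $M_D$, it is
$$
\varphi[y,c_2,t]=(\varpi(y),[c_2,t]),
$$
where $\varpi=w^n\colon Y\to D'$ is holomorphic, and is a submersion near $\partial Y$.

Write $\varphi=\psi\circ\pi$, and define $\hat\varphi\colon M_h\to B$ by $\hat\varphi[x,s]=\varphi(x)$. The loop of maps $\psi\circ H_s\circ\pi$ is constant outside $M_D$, and on $M_D$ it only changes the coordinate in $D'$. Since $D'$ is convex, $\hat\varphi$ is homotopic to $\psi\circ\Pi$. Hence
\begin{equation}\label{e.base}
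\hat\varphi^*H^*(B)\subset\Pi^*H^*(Q).
\end{equation}

Let $T$ be the bundle tangent to the fibres of $M_h\to S^1$. It is stably isomorphic to the tangent bundle of $M_h$. We identify the mapping torus of $M_D$ with $Y\times F\times S^1$, using \eqref{e.product} followed by $(y,v,s)\mapsto(\theta_{2\kappa s}y,v,s)$. In these coordinates, $\hat\varphi(y,v,s)=(\zeta(v,s)\varpi(y),v)$, where $\zeta$ is a smooth function of modulus one. So we can make identifications
$$
T=TY\oplus TF,\qquad \hat\varphi^*TB=\C\oplus TF\qquad\text{on }Y\times F\times S^1,
$$
under which $d\varphi$ becomes $d\varpi\oplus\id$.

Let $L$ be the complex line bundle on $M_h$ which is $\det TY$ on $Y\times F\times S^1$ and $\ker d\varphi$ elsewhere. The two definitions match along the boundary, where $d\varpi$ trivializes $TY/\ker d\varpi$. Outside $Y\times F\times S^1$, a splitting of $d\varphi$ gives an isomorphism between $T$ and $L\oplus\hat\varphi^*TB$. We choose it so that, on the boundary, it comes from a complex linear splitting of $d\varpi$ over $\partial Y$. Then, in $KO(M_h)$, the class $T-L-\hat\varphi^*TB$ is obtained from
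$$
\Delta=[TY]-[\det TY\oplus\C]\in K(Y,\partial Y)
$$
by pulling back to $Y\times F\times S^1$, extending by zero, and forgetting the complex structure.

The two bundles in $\Delta$ have the same determinant, compatibly with their identification over $\partial Y$. Since $SU(2)$ is $2$-connected, this identification extends to the complement of a ball in $Y$. So $\Delta$ is a multiple of the class of a point. Now $Y$ contains two compact curves which meet transversally at exactly one point: the strict transform of $\{w=0\}$, and the adjacent curve in one of the exceptional chains. If $L_1$ and $L_2$ are the associated line bundles, then the class of a point is $\pm(L_1-1)(L_2-1)$. These line bundles are trivialized near $\partial Y$, so their pull-backs extend to $M_h$.

We conclude that $T-\hat\varphi^*TB$ is an integral combination of complex line bundles, regarded as real bundles. As $p$ is odd, the total Pontryagin class is multiplicative, and it equals $1+c_1^2$ on a complex line bundle. The lemma follows from \eqref{e.H2} and \eqref{e.base}.
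\end{proof}

\subsection{Smooth isotopy: proof of Theorem \ref{t.B}}

Let us recall what we need from surgery theory. Let $M$ be any closed simply connected smooth manifold of dimension ten, let $I=[0,1]$, and put $\Sigma=(M\times I)/(M\times\partial I)$. The structure set $\mathcal S$ of $M\times I$ relative to the boundary consists of the classes of homotopy equivalences from a smooth manifold to $M\times I$ which are diffeomorphisms on the boundary. It is a group under stacking.
\begin{itemize}
\item[(S1)] There is an exact sequence of groups $L_{12}(\Z)\to\mathcal S\to[\Sigma,\mathrm{G/O}]$. The image of a structure in $[\Sigma,\mathrm{BSO}]$ is, up to sign, the difference between the stable tangent bundles of its source and of its target \cite[Chapter 10]{Wa}. The first arrow factors through the group $bP_{12}$, which has order $992=2^5\cdot31$ \cite{KM}.
\item[(S2)] A diffeomorphism of $M$ which is pseudo-isotopic to the identity is smoothly isotopic to the identity \cite{Ce}.
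\end{itemize}

\begin{proposition}\label{p.surgery}
Let $M$ be as above, and let $h$ be a diffeomorphism of $M$, of prime order $p>31$, which is homotopic to the identity. Let $\pi\colon M\to Q$ be a map to a finite simply connected complex, inducing an isomorphism in homology with coefficients in $\Z_{(p)}$. Assume that $\pi$ extends to a map $\Pi\colon M_h\to Q$, and that the image of $\Pi^*$ contains the Pontryagin classes of $M_h$ with coefficients in $\Z_{(p)}$. Then $h$ is smoothly isotopic to the identity.
\end{proposition}

\begin{proof}
We first choose a homotopy to the identity which is compatible with $\Pi$. Consider the pairs $(u,J)$, where $u\colon M\to M$ is a map and $J$ is a homotopy from $\pi$ to $\pi\circ u$. Their homotopy classes form a monoid: the product of $(u,J)$ and $(u',J')$ is $u\circ u'$, with the homotopy $J'$ followed by $J\circ u'$. The map $\Pi$ is such a pair, with $u=h$. The $k$-th power of this pair is the composition $\Pi_k$ of $\Pi$ with the covering $M_{h^k}\to M_h$.

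Since $h$ is homotopic to the identity, our pair is equivalent to $(\id,\lambda)$ for some $\lambda\in\pi_1(\Map(M,Q),\pi)$. By (L1) and (L3), the homomorphism of nilpotent groups
$$
\pi_1(\Map(M,M),\id)\longrightarrow\pi_1(\Map(M,Q),\pi)
$$
becomes an isomorphism after localization at $p$. So its image contains $\lambda^k$, for some $k\geq1$ prime to $p$. Then $(\id,\lambda^k)$ is equivalent to the unit of the monoid. This means that there is a homotopy $(u_s)$ from $u_0=\id$ to $u_1=h^k$ such that the homotopy equivalence
$$
E\colon M_{h^k}\to M\times S^1,\qquad E[x,s]=(u_s(x),s),
$$
satisfies $\pi\circ\mathrm{pr}_M\circ E\simeq\Pi_k$.

Write the total Pontryagin class of $M_h$ as $\Pi^*a$, with $a\in H^*(Q;\Z_{(p)})$. Restricting to a fibre, we see that the class of $M$ is $\pi^*a$. The class of $M_{h^k}$ is $\Pi_k^*a=E^*\mathrm{pr}_M^*\pi^*a$. So $E$ preserves Pontryagin classes with coefficients in $\Z_{(p)}$.

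Let $\mathfrak s\in\mathcal S$ be the structure given by $(x,s)\mapsto(u_s(x),s)$, and let $\mathfrak b$ be its image in $[\Sigma,\mathrm{BSO}]$. The collapsing map $M\times S^1\to\Sigma$ is injective in cohomology. It pulls $\mathfrak b$ back to $\pm\big((E^{-1})^*TM_{h^k}-T(M\times S^1)\big)$. Hence the Pontryagin classes of $\mathfrak b$ vanish with coefficients in $\Z_{(p)}$.

The $i$-th Pontryagin class takes the value $\pm(2i-1)!$ or $\pm2(2i-1)!$ on a generator of $\pi_{4i}(\mathrm{BSO})$, and the other homotopy groups of $\mathrm{BSO}$ have order at most two. So the map $\mathrm{BSO}_{(p)}\to\prod_iK(\Z_{(p)},4i)$ is an isomorphism on homotopy groups up to degree $12$. As $\Sigma$ has dimension $11$, it follows that $\mathfrak b$ has finite order prime to $p$.

The kernel of $[\Sigma,\mathrm{G/O}]\to[\Sigma,\mathrm{BSO}]$ is a quotient of $[\Sigma,\mathrm{SG}]$. This group is finite of order prime to $p$, because the orders of the stable homotopy groups of spheres in degrees $1$ to $11$ only involve the primes $2,3,5,7$. The order of $bP_{12}$ is also prime to $p$. By (S1), we have $\mathfrak s^{k'}=1$ for some $k'\geq1$ prime to $p$.

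The structure $\mathfrak s^{k'}$ is represented by a self-map of $M\times I$ which is the identity on $M\times\{0\}$ and $h^{kk'}$ on $M\times\{1\}$. Since it is trivial, there is a diffeomorphism of $M\times I$ with the same boundary values. By (S2), $h^{kk'}$ is smoothly isotopic to the identity. Finally, $kk'$ is prime to $p$, so $h$ is a power of $h^{kk'}$.
\end{proof}

To prove Theorem~\ref{t.B}, take four distinct primes larger than $\max(31,k_0)$, and the first lattice datum. Then $M$ has dimension ten. By Theorem~\ref{t.A}, it is simply connected, and $f^k$ has no fixed point for $1\le k\le k_0$. The map $h$ is a power of $f$, so it is homotopic to the identity. Lemmas~\ref{l.pi1}, \ref{l.homology} and \ref{l.pont} give the other hypotheses of Proposition~\ref{p.surgery}. Thus every element of $\mu_{p_1}$ is smoothly isotopic to the identity. The same holds for the other three primes, and therefore for $f$.

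For $d>5$, we take the map $f\times\id$ on $M\times(S^2)^{d-5}$. \qed

\subsection{Projective examples: proof of Theorem \ref{t.C}}

Take any four distinct odd primes, and the second lattice datum. The groups $\tG$ and $G$ act holomorphically on $W$, and the resolutions are holomorphic. So $M$ is a complex manifold, $\omega$ is a K\"ahler form, and $f$ is an automorphism. In view of Theorem~\ref{t.A}, it only remains to see that $M$ is projective.

The torus $V/\ker\chi=V/(R+iR)$ is a product of copies of the elliptic curve $\C/\Z[i]$. The group $\tG$ acts on $C\times(V/\ker\chi)$ through a finite group, because its linear parts are permutations and its translation parts lie in $\frac1N\Lambda$. The kernel of this action meets $\Lambda$ in $\ker\chi$, and it projects to a subgroup $\Gamma'$ of finite index in $\Gamma$. Hence $M_0$ is the quotient of the projective manifold
$$
C\times(V/\ker\chi)\times(\HH/\Gamma')
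$$
by a finite group, so it is a projective variety. The manifold $M$ is bimeromorphic to $M_0$, and a compact K\"ahler manifold which is bimeromorphic to a projective variety is projective \cite{Mo}. \qed

\end{document}
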